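\documentclass[10pt]{amsart}
\usepackage[margin=1.03in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\hh}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pair}{\operatorname{Pair}}
\newcommand{\csv}{c_{\mathrm{SV}}}
\newcommand{\Ysc}{Y_{\mathrm{sc}}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Virtual area and the Poisson law for saddle connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

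\begin{abstract}
We determine when the saddle connections of a random translation surface of fixed genus at least two obey a Poisson law. For arbitrary Borel sets $B_n$ of bounded area, the number of holonomy vectors in $B_n$ is asymptotically Poisson if and only if the pairs of points of $B_n$ with bounded cross product have volume tending to zero. The surface is drawn from any absolutely continuous measure on a stratum, its area not being fixed. As a consequence, the holonomy set seen from a distant random point is a planar Poisson process. The proof combines estimates for pairs of saddle connections with a martingale argument, in which fluctuations of the Kontsevich--Zorich cocycle cause different saddle connections to be decided at different scales.
\end{abstract}
\maketitle

\section{Introduction}

\paragraph*{\bf Holonomy vectors} A non-zero holomorphic one-form $\om$ on a compact Riemann surface $X$ defines a flat metric with cone points at its zero set $\Sigma$. We call $\om$ a \emph{translation surface} and write $\alpha(\om)$ for its area. Straight segments that begin and end in $\Sigma$ and otherwise avoid it are \emph{saddle connections}. The periods $z_\gamma=\int_\gamma\om$ of the saddle connections form a discrete set $\La_\om\subset\C$. For a Borel set $B\subset\C$, of area $|B|$, put
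$$N(\om,B)=\#(\La_\om\cap B).$$
Since $\La_\om=-\La_\om$, we only consider sets with $B\cap(-B)=\emptyset$.

\paragraph*{\bf Random surfaces} Let $\hh$ be a connected component of a stratum of translation surfaces of genus at least two, with no restriction on the area. Period coordinates give $\hh$ a Lebesgue measure class. The surfaces of area one carry the Masur--Veech probability measure $\mu$, and Veech \cite{Vee} showed that
$$\int N(\om,B)\,d\mu=\csv|B|$$
for a constant $\csv>0$. So the mean is that of a Poisson process. We ask for which sets the whole distribution is Poisson.

\paragraph*{\bf Virtual area} Following Athreya, Fairchild and Masur \cite{AFM}, we call $|z\wedge w|=|\im(\bar zw)|$ the \emph{virtual area} of the pair $(z,w)$. Put
$$\Pair(B)=\operatorname{vol}\{(z,w)\in B\times B:\ |z\wedge w|\le1\}.$$

\paragraph*{\bf Main theorem} Pairs of bounded virtual area turn out to be the only obstruction to the Poisson law. Write $\pi_k(t)=e^{-t}t^k/k!$.

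\begin{Theorem}\label{thm:main}
Let $B_n\subset\C$ be Borel sets with $B_n\cap(-B_n)=\emptyset$ and $\sup_n|B_n|<\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Pair(B_n)\to0$.
\item[(b)] For every absolutely continuous probability measure $\mathsf P$ on $\hh$ and every $k\ge0$,
$$\mathsf P\{N(\om,B_n)=k\}-\int\pi_k\big(\csv|B_n|/\alpha(\om)\big)\,d\mathsf P\longrightarrow0.$$
\item[(c)] For every $k\ge0$,
$$\int_1^2\Big|\mu\{N(\om,rB_n)=k\}-\pi_k\big(\csv r^2|B_n|\big)\Big|\,dr\longrightarrow0.$$
\end{enumerate}
\end{Theorem}

Nothing is assumed about the shape, position or regularity of the sets. They may be thin, fractal, periodic at arbitrarily small scales, or spread over many distances from the origin. The average over $r$ in (c) is used in the proof, and we do not know whether (a) implies the Poisson law for each fixed $r$.

\paragraph*{\bf Single surfaces} Applying the theorem to two windows at once gives statistics of an individual surface. In the following statements the law of a point process is taken with $\om$ fixed, and it converges in probability as a function of $\om$.

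\begin{Cor}\label{cor:plane}
Let $v$ be uniformly distributed in the disc $|v|\le R$. As $R\to\infty$, the law of $\La_\om-v$ converges in $\mu$-probability to that of the planar Poisson process of intensity $\csv$.
\end{Cor}

\begin{Cor}\label{cor:modone}
Let $s$ be uniformly distributed in $[0,1]$ and let $\mathsf P$ be as in (b). As $R\to\infty$, the law of
$$\big\{R^2(|z|-s+j):\ z\in\La_\om/\pm,\ |z|\le R,\ j\in\Z\big\}$$
converges in $\mathsf P$-probability to that of the Poisson process on $\R$ of intensity $\pi\csv/(2\alpha(\om))$.
\end{Cor}

Corollary~\ref{cor:plane}, and with it the theorem, is false in genus one, where $\La_\om$ lies in a lattice.

\subsection{History and prior results} Eskin and Masur \cite{EMa} proved the law of large numbers for $N(\om,B)$ in large discs, for almost every $\om$. Athreya, Cheung and Masur \cite{ACM} showed that the counts have a finite second moment. They also observed that the third moment is infinite, so $\La_\om$ itself is not a Poisson process. In \cite{AFM} the comparison with Poisson processes is made a guiding question, and pairs of bounded virtual area are shown to grow quadratically, as they do for a Poisson process. Bonnafoux \cite{Bon} extended this to all ergodic invariant measures. Burrin and Fairchild \cite{BF} and Gottlieb Fenves \cite{GF} computed pair statistics for lattice surfaces and for torus covers. These results concern the first two moments.

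\paragraph*{\bf Poisson limits} Masur, Rafi and Randecker \cite{MRR} obtained a Poisson limit for short saddle connections as the genus tends to infinity, and Fu and Sanchez \cite{FS} obtained one for slopes. In fixed genus, gaps between directions were studied by Athreya and Chaika \cite{AC}, and the known gap laws are not exponential. This agrees with Theorem~\ref{thm:main}, because the thin sectors involved violate (a). Corollary~\ref{cor:modone} describes the lengths modulo one at the scale of their mean spacing; their equidistribution is the subject of \cite{CR,DR}. For lattice points, Sinai \cite{Sin} and Major \cite{Maj} proved Poisson laws in thin strips along a random curve. There the randomness has infinitely many parameters, while a stratum has only finitely many.

\subsection{Strategy of proof} We deform $\om$ along a line $\om+v\eta$, where $\eta$ is the real cohomology class belonging to the second Lyapunov exponent. The period of a homology class $\gamma$ then moves horizontally at speed $\eta(\gamma)$, and this speed also governs how quickly a saddle connection in that class is destroyed. By a central limit theorem for the Kontsevich--Zorich cocycle, two long saddle connections usually have very different speeds, even when their lengths are equal. So if we reveal the digits of $v$ one at a time, different classes are decided at different moments.

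\paragraph*{\bf Pairs} This reduces a statement about all moments to two statements about pairs. The conditional probabilities, each taken shortly before its class is decided, must add up to a constant. The martingales of different classes must have small brackets. We prove both for pairs of large virtual area, and hypothesis (a) says that no other pairs matter.

\paragraph*{\bf Sources of the method} Deducing a Poisson law from a deterministic compensator goes back to Brown \cite{Bro}. Separation of speeds is also the mechanism behind Poisson statistics for lacunary sequences \cite{RZ}. Averaging over dilations to smooth a second moment is a classical device in the geometry of numbers, used for holonomy vectors in \cite{BF}. That Oseledets flags are constant along unstable leaves is used throughout \cite{EMi}.

\subsection{Organization of the paper} In \S\ref{sec:nec} we show that (a) is necessary. In \S\ref{sec:tools} we collect what we need about the cocycle and construct the deformation. In \S\ref{sec:mart} we define the martingales, state Propositions~\ref{prop:comp} and~\ref{prop:bracket}, and deduce the theorem and its corollaries from them. Pairs are counted in \S\ref{sec:pairs}, and the two propositions are proved in \S\ref{sec:errors}. The cocycle estimates are proved in \S\ref{sec:cocycle}. The letters $c,C$ denote positive constants that may change from line to line.

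\section{Sets that concentrate}\label{sec:nec}

Let $\mathbb D$ be the unit disc and put $\kappa(B)=\sup_{g\in SL(2,\R)}|B\cap g\mathbb D|$. A bounded set is covered by finitely many ellipses $g\mathbb D$. Two points of $g\mathbb D$ have virtual area at most $1$. For fixed $z$, the set $\{w:|w|\le|z|,\ |z\wedge w|\le1\}$ lies in a centered rectangle of area $4$. Hence
$$\kappa(B)^2\le\Pair(B)\le C|B|\kappa(B),$$
and (a) is equivalent to $\kappa(B_n)\to0$.

\begin{proof}[Proof that (b) and (c) each imply (a)]
Suppose (a) fails. Passing to a subsequence and using the $SL(2,\R)$-invariance of $\mu$, we may assume $|B_n\cap\mathbb D|\ge\kappa_0>0$.

The Siegel--Veech formula for cylinders of prescribed area \cite{Vor} shows that the expected number of cylinders with circumference in $[1/k,2/k]$ and height in $[1/4,1/2]$ is at least $ck^{-3}$. For large $k$ such cylinders are disjoint, so their number is bounded. Thus a set of surfaces of measure at least $ck^{-3}$ has such a cylinder. The saddle connections crossing it give at least $ck$ holonomy vectors with length in $[1/4,1]$.

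Choose $g$ at random in a large fixed ball of $SL(2,\R)$. Each of these vectors is sent into $rB_n$ with probability at least some $c(\kappa_0)>0$, for all $r\in[1,2]$. So, with probability bounded below, a fixed proportion of them is. By invariance,
$$\mu\{N(\om,rB_n)\ge ck\}\ge ck^{-3},$$
uniformly in $n$ and $r$. Poisson laws of bounded mean have exponentially small tails. Hence (c) fails, and (b) fails for the law of $\om/r$.
\end{proof}

\section{The cocycle and Siegel--Veech measures}\label{sec:tools}

\subsection{Background} We remove from $\hh$ the closed invariant null set of surfaces with a non-trivial translation automorphism. Let $\mu_\alpha$ be the copy of $\mu$ on the surfaces of area $\alpha$. The smooth measure $m=\int\mu_\alpha\,d\alpha/\alpha$ is invariant under $GL^+(2,\R)$. Write $r_\theta$ for a rotation and
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$

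\paragraph*{\bf Norms} On $H^1(X,\Sigma;\C)$ we use the norm $\|\eta\|_\om=\sup|\eta(\gamma)|/|z_\gamma|$ of \cite{AGY}, the supremum being over saddle connections. Classes are identified along paths by parallel transport. We have $\|\eta\|_{g\om}\le\|g^{-1}\|\,\|\eta\|_\om$. Along a path with velocity $\xi$, the function $\log\|\eta\|$ changes at rate at most $\|\xi\|$ \cite[\S5]{AG}. So norms change by a factor of at most $2$ along a linear path whose displacement has initial norm at most $1/2$.

Let $\langle\cdot,\cdot\rangle$ be the intersection form. Its kernel in $H^1(X,\Sigma;\R)$ is the space $\mathrm{Rel}$ of classes vanishing on closed curves. Let $H_0(\om)$ be the space of real classes orthogonal to $\re\om$ and $\im\om$. For $\om'=g\om$, let $G(\om,\om')$ be the logarithm of the norm of the transport $H_0(\om)\to H_0(\om')$, and put $G_t(\om)=G(\om,g_t\om)$. Moving either surface by $g\in SL(2,\R)$ changes $G$ by at most $\log\|g\|$.

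\paragraph*{\bf Known results} We use four theorems.
\begin{enumerate}
\item[(K1)] The representation of $SL(2,\R)$ on $L^2(\mu)$ has a spectral gap \cite{AGY}. By \cite{Rat}, the circle average $\mathcal A_tf(\om)=\frac1{2\pi}\int f(g_tr_\theta\om)\,d\theta$ has norm $O(e^{-ct})$ on rotation invariant functions of mean zero. Also, $u_s$ mixes smooth compactly supported functions at a polynomial rate, with constants controlled by a $C^j$ norm.
\item[(K2)] The Lyapunov spectrum of $H_0$ is symmetric. Its top exponent $\lambda$ is simple and satisfies $0<\lambda<1$, while the exponents of $\mathrm{Rel}$ vanish \cite{For,AV}.
\item[(K3)] After labelling the zeros, the algebraic hull of the action on $H_0$ is the group of all linear maps that preserve $\langle\cdot,\cdot\rangle$ and fix $\mathrm{Rel}$ pointwise \cite{EFW}.
\item[(K4)] Under $\mu$, the variable $(G_t-\lambda t)/\sqrt t$ converges in law to a Gaussian of positive variance \cite{ASF}.
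\end{enumerate}
In \cite{ASF} the last result is stated for the Hodge norm of a vector in absolute cohomology. By Oseledets' theorem, its logarithm differs from $G_t$ by a tight family of random variables.

Let $E^+(\om)\subset H_0(\om)$ be the Oseledets line that $g_{-t}$ contracts at rate $\lambda$. It is equivariant under upper triangular matrices. The next proposition is proved in \S\ref{sec:cocycle}.

\begin{Prop}\label{prop:cocycle}
Let $\eta$ span $E^+(\om)$.
\begin{enumerate}
\item[(i)] For almost every $\om$, we have $\eta(\gamma)\ne0$ for all non-zero $\gamma\in H_1(X,\Sigma;\Z)$.
\item[(ii)] For all $t,D\ge0$, we have $\mu\{\|\eta\|_{g_t\om}<e^{G_t(\om)-D}\|\eta\|_\om\}\le Ce^{-cD}$.
\item[(iii)] There are functions $e_t\geq 0$, with $\int e_t\,d\mu=O(t^{-j})$ for every $j$, such that for every interval $I$ of length $t^{1/8}$,
$$|\{s\in[0,1]:G_t(u_{-s}\om)\in I\}|\le Ct^{-1/10}+e_t(\om).$$
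\end{enumerate}
\end{Prop}

\subsection{Marks} From now on a \emph{class} $\gamma$ is a primitive element of $H_1(X,\Sigma;\Z)$ whose period $z_\gamma$ lies in the upper half-plane $\HH$. The homology class of a saddle connection is primitive. On almost every surface, distinct classes have non-parallel periods.

Let $P$ be the group generated by $g_t$ and $u_s$. For $z\in\HH$, let
$$p_z=g_{\log\im z}\,u_{-\re z/\im z}$$
be the element of $P$ with $p_zz=i$. Let $Y$ be the manifold of pairs $(\om,\gamma)$ with $z_\gamma=i$. The \emph{mark} of a class $\gamma$ on $\om$ is $y_\gamma=(p_{z_\gamma}\om,\gamma)\in Y$. We use the same letter for a mark and for its underlying surface.

The group $P$ acts simply transitively on $\HH$, preserves area, and does not change marks. Hence there are smooth measures $\nu_\alpha$ on the area levels of $Y$ such that
\begin{equation}\label{eq:SV}
\int\sum_\gamma F(z_\gamma,y_\gamma)\,d\mu_\alpha=\iint F(z,y)\,dz\,d\nu_\alpha(y).
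\end{equation}
Put $\nu=\int\nu_\alpha\,d\alpha/\alpha$. The open set $\Ysc\subset Y$ on which $\gamma$ is represented by a saddle connection has $\nu_\alpha(\Ysc)=\csv/\alpha$. If $z_\gamma$ and $y_\gamma$ are confined to compact sets, the number of classes is bounded uniformly in $\om$.

\subsection{The deformation}\label{sec:leaves} The plane $E^+(\om)\oplus\R\im\om$ consists of the real classes that $g_{-t}$ contracts at rate at least $\lambda$. In a small period chart, surfaces with the same imaginary part stay at bounded distance under $g_{-t}$. So this plane depends only on $\im\om$. Choose a vector $\eta_0(\im\om)$ completing $\im\om$ to a basis of it, and put
$$\eta(\om)=\eta_0-\frac{\langle\re\om,\eta_0\rangle}{\langle\re\om,\im\om\rangle}\,\im\om\ \in E^+(\om).$$
We can arrange that $\|\eta(\om)\|_\om\asymp1$. The plane is isotropic, so $\eta$ and the area are constant along each line $v\mapsto\om+v\eta(\om)$. This local flow acts by a translation on each affine plane parallel to $E^+\oplus\R\im\om$, and so it preserves $m$. For almost every $\om$ the line is defined for all $v\in\R$, because $g_{-t}$ contracts it and $g_{-t}\om$ is recurrent.

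For $y=(\om,\gamma)\in Y$, let $\eta_y\in E^+(\om)$ be normalized by $\eta_y(\gamma)=1$, and define
$$\phi_vy=\big(u_{-v}(\om+v\eta_y),\gamma\big).$$
Moving a pair $(\om,\gamma)$ along its line so that $z=z_\gamma$ becomes $z+v$ changes its mark from $y$ to $\phi_{v\im z}\,y$. This motion is a time change of the local flow by a factor that is constant on orbits. By \eqref{eq:SV}, the flow $\phi$ preserves $\nu$.

\begin{lemma}\label{lem:escape}
On any compact range of areas, $\nu(\Ysc\cap\phi_v\Ysc)\to0$ as $|v|\to\infty$.
\end{lemma}

\begin{proof}
Choose $\lambda_-<\lambda<\lambda_+$ with $2\lambda_+<1+\lambda_-$. Let $Y^{(j)}$ be the set of marks $y$ such that $|\xi(\gamma)|\le je^{\lambda_+t}\|\xi\|_{g_{-t}y}$ for all $\xi\in H_0(y)$ and $t\ge0$. These sets exhaust $Y$ up to a null set. By dominated convergence it suffices to show that, for almost every $y=(\om,\gamma)$, the set of $v$ with $\phi_vy\in Y^{(j)}$ is bounded.

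Fix $\xi\in H_0(y)$ with $\langle\xi,\eta_y\rangle\ne0$. The real part of $\phi_vy$ is $\re\om+v(\eta_y-\im\om)$. Hence $\xi'=\xi+\Theta\im\om$ lies in $H_0(\phi_vy)$, where $\Theta=v\langle\xi,\eta_y\rangle/\alpha$. Moreover $\Theta=\xi'(\gamma)-\xi(\gamma)$.

Define $t$ by $e^{(1+\lambda_-)t}=|v|$. For large $|v|$ the norms at $g_{-t}y$ and $g_{-t}\phi_vy$ are comparable. At these surfaces $\|\xi\|\le Ce^{\lambda_+t}$ and $\|\im\om\|\le Ce^{-t}$. If $\phi_vy\in Y^{(j)}$, it follows that
$$|\Theta|\le Ce^{\lambda_+t}\big(e^{\lambda_+t}+|\Theta|e^{-t}\big).$$
So $|v|\le Ce^{2\lambda_+t}$, which bounds $|v|$.
\end{proof}

\section{Martingales and their properties}\label{sec:mart}

\subsection{Reductions} Assume (a). We will prove that, for every $\Psi\in L^1(m)$ supported on a compact range of areas and every $0\le\zeta\le1/2$,
\begin{equation}\label{eq:goal}
\sup_{|\chi|\le1}\left|\int\chi(\alpha)\Big[(1-\zeta)^{N(\om,B_n)}-e^{-\zeta\csv|B_n|/\alpha}\Big]\Psi\,dm\right|\longrightarrow0,
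\end{equation}
the supremum being over measurable functions of the area. By the continuity theorem for generating functions, taking $\chi=1$ gives (b). Taking $\Psi$ to be the indicator of a range of areas gives (c).

By linearity and density, we may assume that $\Psi$ is a continuous probability density, compactly supported in a small chart. We may also assume that the areas in this chart lie in an interval $(\alpha_1,e\alpha_1)$. In this section and in \S\ref{sec:errors} we restrict $m$, $\nu$ and $Y$ to this range of areas, so that $m$ is a probability measure. We extend $\eta(\om)$ measurably from the chart, keeping $\eta(\om)\in E^+(\om)$ and $\|\eta(\om)\|_\om\asymp1$.

We may pass to subsequences, rotate, and replace points of $B_n$ by their negatives. By \eqref{eq:SV} we may also discard a part of $B_n$ of arbitrarily small area. Rotate so that the limiting distribution of directions has no horizontal atom. Since $\kappa(B_n)\to0$, we can then assume that each $B=B_n$ is bounded and that
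\begin{equation}\label{eq:high}
B_n\subset\{|\re z|\le C\im z\},\qquad\inf_{z\in B_n}\im z\to\infty.
\end{equation}

\subsection{Decomposing the set} Fix a small $\epsilon>0$. Let $Y_1$ be the set of $y\in\Ysc$ whose component in $\{v:\phi_vy\in\Ysc\}$ has length at least $\delta_0$. Choose $\delta_0<1$ so that $\nu(\Ysc\setminus Y_1)\le\epsilon$. By Lemma~\ref{lem:escape} we can choose $S\ge1$ with
\begin{equation}\label{eq:S}
\frac1{S^2}\int_{-S}^S\int_{-S}^S\nu(\phi_vY_1\cap\phi_{v'}Y_1)\,dv\,dv'\le\epsilon.
\end{equation}
For $s>0$ put $Y_1^s=\bigcup_{|v|\le s}\phi_vY_1$. Since $Y_1$ is a union of orbit segments of length at least $\delta_0$, we have $\nu(Y_1^s)\le2(1+s/\delta_0)\nu(Y_1)$.

Cut the horizontal line at height $h$ into intervals of length $\delta_0/h$, and subdivide them dyadically. Consider the maximal intervals $J$ of this system in which $B$ has density greater than $\epsilon$. They are disjoint, they cover almost all of $B$, and their union has area at most $|B|/\epsilon$. There are two kinds.
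\begin{itemize}
\item If $|J|=\delta_0/h$, we call $J$ \emph{full} and put $r_J=S/h$.
\item Otherwise we call $J$ \emph{sparse} and put $r_J=|J|$. The density of $B$ in $J$ is then at most $2\epsilon$.
\end{itemize}
Let $J^*$ be the $r_J$-neighborhood of $J$ in its line, and let $\beta=\sum_J\one_{J^*}$. Then $\int\beta$ is bounded independently of $n$. Since $r_Jh\le S$, for every compact $Q\subset\HH$ we have
\begin{equation}\label{eq:beta}
\sup_{p\in P}\int_{pQ}\beta\le C(Q,\epsilon,\delta_0,S)\,\kappa(B_n)\longrightarrow0.
\end{equation}

\subsection{A scale invariant filtration} Let $(\ell_k)_{k\in\Z}$ be random lengths whose ratios $\ell_{k-1}/\ell_k$ equal $2$ or $3$ with equal probability, and such that $\{\log\ell_k\}$ is a stationary renewal process. Let $I_k\ni0$ be nested intervals with $|I_k|=\ell_k$, where $I_k$ is one of the two or three equal parts of $I_{k-1}$, chosen uniformly and independently. The law of the family $\{I_k\}$ is invariant under multiplication by any non-zero real number. We index it so that $I_0$ is the first interval of length at most $\ell$, a small constant.

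Let $\mathbf I(r)$ be the first interval of length at most $r$, divided by $r$. It lies in $[-1,1]$, has length at least $1/3$, and its law does not depend on $r$. Since $\log2/\log3$ is irrational, the renewal theorem gives
\begin{equation}\label{eq:renewal}
\big(\mathbf I(r),\mathbf I(r')\big)\text{ converges in law to an independent pair as }r'/r\to0.
\end{equation}

We use two probability measures. Under $\PP$, with expectation $\E$, the surface $\om$ has law $m$ and is independent of the intervals. Under $\PP_\Psi$, we draw $\om_0$ with law $\Psi\,dm$, independently of the intervals, and set $\om=\om_0-(\inf I_0)\eta(\om_0)$. The local flow preserves $m$, so $\PP_\Psi\le(\sup\Psi)\PP$. We take $\ell$ so small that the law of $\om$ under $\PP_\Psi$ is within $\epsilon$ of $\Psi\,dm$ in total variation.

For $k\ge0$, let $\mathcal F_k$ be generated by $\om_0$, by all the lengths, and by the positions of $I_1,\dots,I_k$ inside $I_0$. Given $\mathcal F_k$, the surface $\om$ is uniformly distributed on a known segment, namely $\om+I_k\eta$. The area, the speeds $\eta(\gamma)$ and the heights $\im z_\gamma$ are $\mathcal F_0$-measurable.

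\subsection{The martingales} Let $\gamma$ be a class and $J$ an interval at the height of $z_\gamma$. We say that $(\gamma,J)$ is a \emph{hit} if $z_\gamma\in B\cap J$ and $y_\gamma\in Y_1$. Let $M_{\gamma,J}(k)$ be the proportion of $v\in I_k$ for which $(\gamma,J)$ is a hit on $\om+v\eta$. Under $\PP_\Psi$ and for $k\ge0$, this is the conditional probability of a hit given $\mathcal F_k$.

Let $k_{\gamma,J}$ be the first $k\in\Z$ with $\ell_k|\eta(\gamma)|\le r_J$, and define
$$A_{\gamma,J}=M_{\gamma,J}(k_{\gamma,J}),\qquad X_{\gamma,J}(k)=\big(M_{\gamma,J}(k)-A_{\gamma,J}\big)\one_{k\ge k_{\gamma,J}},\qquad A_\gamma=\sum_JA_{\gamma,J},\qquad A=\sum_\gamma A_\gamma.$$
Call $(\gamma,J)$ \emph{active} if $A_{\gamma,J}>0$. This forces $z_\gamma\in J^*$ and $y_\gamma\in Y_1^S$. So by \eqref{eq:SV} the expected number of active pairs is bounded independently of $n$. Almost surely every hit is active.

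For almost every mark, $\|\eta_y\|_{g_{-t}y}\to0$ as $t\to\infty$. By \eqref{eq:high}, it follows that with probability tending to one, every active pair has $|\eta(\gamma)|$ large and hence $k_{\gamma,J}\ge0$.

Write $[X,X']_k=\sum_{l\le k}\Delta X(l)\Delta X'(l)$ for the bracket of two sequences, where $\Delta X(l)=X(l)-X(l-1)$. The next two propositions are proved in \S\ref{sec:errors}.

\begin{Prop}\label{prop:comp}
There is $C$, independent of $\epsilon$, such that for all large $n$,
$$\E\sum_\gamma A_\gamma^2\le C\epsilon\qquad\text{and}\qquad\E\big|A-\csv|B|/\alpha\big|\le C\sqrt\epsilon.$$
\end{Prop}

\begin{Prop}\label{prop:bracket}
As $n\to\infty$, the maximum of $\sup_k\big|[X_{\gamma,J},X_{\gamma',J'}]_k\big|$ over all active $(\gamma,J)$ and $(\gamma',J')$ with $\gamma\ne\gamma'$ tends to zero in $\PP$-probability.
\end{Prop}

Small brackets are enough to control products.

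\begin{lemma}\label{lem:product}
Fix $p$. For each $n$ let $Z_1,\dots,Z_p$ be martingales with $Z_i(0)=1$, bounded in every $L^q$ uniformly in $n$. Suppose $\sup_k|[Z_i,Z_j]_k|\to0$ in probability for $i\ne j$. Then the conditional expectation of $\prod_iZ_i(\infty)$ given $\mathcal F_0$ tends to $1$ in $L^1$.
\end{lemma}

\begin{proof}
By Burkholder's inequality the total variation of each bracket is bounded in every $L^q$, so the convergence holds in every $L^q$. Write $Z_1Z_2=Z+[Z_1,Z_2]$, where $Z$ is the martingale with
$$\Delta Z(l)=Z_1(l-1)\Delta Z_2(l)+Z_2(l-1)\Delta Z_1(l).$$
By induction on $p$ it suffices to show that $\sup_k|[Z,Z_j]_k|\to0$ for $j\ge3$. With $U=[Z_2,Z_j]$, summation by parts gives
$$\sum_{l\le k}Z_1(l-1)\Delta U(l)=Z_1(k)U(k)-\sum_{l\le k}U(l-1)\Delta Z_1(l)-\sum_{l\le k}\Delta U(l)\Delta Z_1(l).$$
The first term tends to zero uniformly in $k$, and so does the second by Burkholder's inequality. The third is at most $\big(\sup|\Delta U|\cdot\sum|\Delta U|\cdot[Z_1,Z_1]_\infty\big)^{1/2}$. The other half of $[Z,Z_j]$ is symmetric.
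\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove \eqref{eq:goal}. We work under $\PP_\Psi$. Put $C_0=1+\sup_n\csv|B_n|/\alpha_1$. Choose $p$ so that, for all $n$, there are more than $p$ active pairs with probability at most $\epsilon$.

List the active pairs with $k_{\gamma,J}\ge0$ in order of increasing $k_{\gamma,J}$, breaking ties by a fixed rule. Keep the longest initial segment that has at most $p$ pairs and satisfies $\sum A_{\gamma,J}\le C_0$. Whether a pair is kept is known at time $k_{\gamma,J}$. Number the classes that occur as $\gamma_1,\gamma_2,\dots$ in order of first appearance. Put
$$Z_i=1-\zeta\sum_{J:\ (\gamma_i,J)\text{ kept}}X_{\gamma_i,J},$$
with $Z_i=1$ if there is no $i$th class. These are uniformly bounded martingales, and $0\le\prod_iZ_i(\infty)\le e^{C_0}$. By Proposition~\ref{prop:bracket} and Lemma~\ref{lem:product}, the conditional expectation of this product given the area tends to $1$ in $L^1$.

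By Proposition~\ref{prop:comp}, outside an event of probability $O(\sqrt\epsilon)$ every active pair is kept and the number of hits is $N=N(\om,B)$. In that case
$$\prod_iZ_i(\infty)=\prod_\gamma\big(1+\zeta A_\gamma-\zeta\one_{\gamma\text{ is hit}}\big)=(1-\zeta)^Ne^{\zeta A}\exp O\Big(\sum_\gamma A_\gamma^2+N\max_\gamma A_\gamma\Big).$$
The mean of $N$ is bounded. By Proposition~\ref{prop:comp} again, for large $n$ the $L^1$ distance from $\prod_iZ_i(\infty)$ to $(1-\zeta)^Ne^{\zeta\csv|B|/\alpha}$ is at most a quantity that tends to zero with $\epsilon$. Multiplying by $\chi(\alpha)e^{-\zeta\csv|B|/\alpha}$ and integrating gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:plane} and~\ref{cor:modone}]
Let $E$ be a finite union of rectangles. A centered ellipse of area $\pi$ meets $v+E$ in area $O(1/|v|)$. So Theorem~\ref{thm:main} applies to $v+E$, and also to $(v+E)\cup(v'+E)$, outside a vanishing proportion of pairs $(v,v')$.

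Let $F_R(\om)$ be the proportion of $v$ with $N(\om,v+E)=0$, and put $F=e^{-\csv|E|/\alpha}$. By (b), for every absolutely continuous $\mathsf P$ we have $\int F_R\,d\mathsf P\to\int F\,d\mathsf P$ and $\int F_R^2\,d\mathsf P\to\int F^2\,d\mathsf P$. Hence $F_R\to F$ in $\mathsf P$-probability. Take $\mathsf P$ supported on areas in $[1,1+\delta]$ and rescale. By the Siegel--Veech formula, this changes $F_R$ by $O(\delta)$ in mean. Letting $\delta\to0$, we obtain the convergence in $\mu$-probability.

By \cite{EMa}, the average of $N(\om,v+E)$ over $v$ tends to $\csv|E|$ for almost every $\om$. Convergence of void probabilities and of means implies convergence to a simple point process \cite[Proposition 16.17]{Kal}. Applying this along subsequences, with a countable family of sets $E$, proves Corollary~\ref{cor:plane}.

For Corollary~\ref{cor:modone}, let $E$ be a finite union of intervals and use the sets
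$$\{z\in\HH:\ |z|\le R,\ |z|\in s+R^{-2}E+\Z\}.$$
Their area tends to $\pi|E|/2$. A centered ellipse with semi-axes $L\ge1$ and $1/L$ meets each centered circle in length $O(1/L)$, so it meets such a set in area $O(R^{-2})$. The same argument applies.
\end{proof}

\section{Counting pairs}\label{sec:pairs}

In this section all areas are allowed, and constants are uniform on compact ranges of areas.

\subsection{Boxes} For $T\ge1$ and $0<\vartheta\le1$, a \emph{box of type} $(T,\vartheta)$ is the image under an element of $P$ of
$$\{1\le\im z\le1+\vartheta,\ \ 0\le\re z/\im z\le T\}.$$
Its area is comparable to $T\vartheta$.

\begin{lemma}\label{lem:LLN}
For $\psi\in C_c^\infty(Y)$ and any box $\Delta$ of type $(T,\vartheta)$,
$$\int\Big|\sum_{z_\gamma\in\Delta}\psi(y_\gamma)-\nu_\alpha(\psi)|\Delta|\Big|\,d\mu_\alpha\le C_\psi T^{1-c}.$$
\end{lemma}

\begin{proof}
By invariance we may take $\Delta$ to be the model box. Choose $\chi$ smooth at scale $\delta$, supported in a fixed compact subset of $\HH$, so that $\int_0^T\chi(u_{-s}z)\,ds$ is within $O(1+\delta T)$ of $\one_\Delta$ in $L^1$. By \eqref{eq:SV}, up to this error the sum equals $\int_0^T\Phi(u_{-s}\om)\,ds$, where $\Phi=\sum_\gamma\chi(z_\gamma)\psi(y_\gamma)$. This function is smooth and compactly supported. By (K1), the integral is within $O(\delta^{-C}T^{1-c})$ of its mean in $L^2$. Take $\delta$ to be a small negative power of $T$.
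\end{proof}

\subsection{Good marks} Fix a compact set $\KK\subset Y$ and $M\ge1$. A mark $y=(\om,\gamma)\in\KK$ is \emph{regular} if
\begin{equation}\label{eq:regular}
\big|\log\|\eta_y\|_{g_{-\tau}y}+G(g_{-\tau}y,y)\big|\le M+\tau^{1/10}\qquad\text{for all }\tau\ge0.
\end{equation}
It is \emph{good} if, in addition, every other class $\gamma'$ on $\om$ with $y_{\gamma'}\in\KK$ and $\im z_{\gamma'}\le1$ satisfies
\begin{equation}\label{eq:good}
|\re z_{\gamma'}|\,\im z_{\gamma'}\ge(M+|\log\im z_{\gamma'}|)^{-2}.
\end{equation}

For fixed $\KK$, almost every $y\in\KK$ is good once $M$ is large. To see this, note that Proposition~\ref{prop:cocycle}(ii) and the Borel--Cantelli lemma give the growth estimate \eqref{eq:regular}, for some $M$, on almost every surface. Also, for every $C$ the region
$$\{0<\im z\le C,\ \ |\re z|\im z\le C(1+|\log\im z|)^{-2}\}$$
has finite area. So on almost every surface, each of these regions contains finitely many classes with mark in $\KK$. Both properties are $P$-invariant, so they hold $\nu$-almost everywhere. The finitely many classes that could violate \eqref{eq:good} almost surely have non-zero real part.

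Suppose $\gamma\ne\gamma'$ have good marks and periods $z,z'$ with $\im z\le\im z'$. Write $w=p_zz'=a+ib$, so that $|a|=|z\wedge z'|$ and $b=\im z'/\im z$. On the surface $y_{\gamma'}$ the period of $\gamma$ is $-a+i/b$. Hence $w$ lies in
$$W=\{a+ib:\ b\ge1,\ |a|\ge b\,(M+\log b)^{-2}\}.$$
For each $A_0$, the set $W\cap\{|a|\le A_0\}$ is compact and avoids the imaginary axis.

\subsection{The pair measure} For distinct classes, $\om\mapsto(z_\gamma,z_{\gamma'})$ is a surjective linear map in period coordinates. So $m$ induces a smooth fibre measure $\Pi_w$ on the triples $(\om,\gamma,\gamma')$ with $z_\gamma=i$ and $z_{\gamma'}=w$. On such triples we write $y=y_\gamma$, $y'=y_{\gamma'}$ and $\rho=\eta(\gamma')/\eta(\gamma)$. By $P$-invariance,
\begin{equation}\label{eq:pairSV}
\int\sum_{\gamma\ne\gamma'}F(z_\gamma,z_{\gamma'},y_\gamma,y_{\gamma'},\rho)\,dm=\iiint F(z,z',y,y',\rho)\,d\Pi_{p_zz'}\,dz\,dz'.
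\end{equation}
The matrices $\mathsf h=\left(\begin{smallmatrix}r&0\\\sigma&1\end{smallmatrix}\right)$ with $r>0$ fix $i$, and
\begin{equation}\label{eq:equiv}
\mathsf h_*\Pi_w=r^2\,\Pi_{\mathsf hw}.
\end{equation}
This identity is where we use the freedom to vary the area.

\begin{Prop}\label{prop:pairs}
Fix $\KK$ and $M$. Uniformly in $w=a+ib\in W$, the following hold.
\begin{enumerate}
\item[(i)] $\Pi_w\{y,y'\in\KK\}\le C$.
\item[(ii)] For non-negative $\psi,\psi'\in C_c(Y)$, as $|a|\to\infty$,
$$\int\psi(y)\psi'(y')\,d\Pi_w\le\int\nu_\alpha(\psi)\nu_\alpha(\psi')\,\frac{d\alpha}\alpha+o(1).$$
\item[(iii)] As $|a|\to\infty$, we have $\sup_{k\in\R}\Pi_w\big\{y,y'\text{ regular},\ \big|\log|\rho|-k\big|\le1\big\}\to0$.
\end{enumerate}
\end{Prop}

\begin{proof}
\textbf{Averaging over a box.} Fix a small $\delta>0$. Put $\vartheta=\delta\min(1,|a|/b)$ and
$$\Delta=\{a'+ib':\ |a'/b'-a/b|\le\delta|a|/b,\ \ b\le b'\le(1+\vartheta)b\}.$$
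When $|a|$ is large this is a box of type $(T,\vartheta)$ with $T=2\delta|a|b$, and $\vartheta\ge c(\log T)^{-2}$ because $w\in W$.

Each point $a'+ib'$ of $\Delta$ equals $\mathsf hw$ with $r=1+O(\delta)$ and $|\sigma|\le\delta\min(1,b/|a|)$. The matrix $\mathsf h$ moves $y$ by $\mathsf h$, and it moves $y'$ by $p_{\mathsf hw}\mathsf hp_w^{-1}=\left(\begin{smallmatrix}r&0\\\sigma/bb'&1\end{smallmatrix}\right)$. Both are within $O(\delta)$ of the identity. If $F\ge0$ and $F^+\circ\mathsf h\ge F$ for all these $\mathsf h$, then \eqref{eq:equiv} gives
\begin{equation}\label{eq:smooth}
\int F\,d\Pi_w\le\frac{1+O(\delta)}{|\Delta|}\int_Y\sum_{z_{\gamma'}\in\Delta}F^+\,d\nu(y).
\end{equation}
For bounded $|a|$, the area $|\Delta|$ is bounded below and the number of terms with $y'$ in a compact set is bounded. So (i) will follow from (ii).

\textbf{Thickening.} If $|z-i|\le\delta\vartheta$, then $p_z^{-1}\Delta$ lies in a box $\Delta^+$, independent of $z$, with $|\Delta^+|\le(1+O(\delta))|\Delta|$. So the count in $\Delta$ on $y$ is at most the count in $\Delta^+$ on $p_z^{-1}y$, and the marks are the same. By \eqref{eq:SV}, for any function $E\ge0$ on $\hh$ and compact $\KK'\subset Y$,
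\begin{equation}\label{eq:thick}
\int_{\KK'}\ \operatorname*{avg}_{|z-i|\le\delta\vartheta}E(p_z^{-1}y)\,d\nu(y)\le C(\delta\vartheta)^{-2}\int E\,dm,
\end{equation}
where the last integral is over a compact range of areas.

\textbf{Proof of (ii).} Take $F^+=\psi_+(y)\psi'_+(y')$, with smooth majorants that converge to $\psi$ and $\psi'$ as $\delta\to0$. Apply \eqref{eq:thick} to the error in Lemma~\ref{lem:LLN} for $\psi_+'$ and $\Delta^+$. This error contributes $O(\vartheta^{-3}T^{-c})=o(1)$ to \eqref{eq:smooth}. The main term is $(1+O(\delta))\int\nu_\alpha(\psi_+)\nu_\alpha(\psi'_+)\,d\alpha/\alpha$. Now let $\delta\to0$.

\textbf{Proof of (iii).} Define $\tau_0$ by $e^{2\tau_0}=\max(1,|a|/b)$, and put $\tau=\tau_0+\log b$. Then $\tau\to\infty$, and $g_{-\tau}y'=u_sg_{-\tau_0}y$ with $|s|\le1$. Since $\eta_y=\rho\,\eta_{y'}$, regularity gives
$$\log|\rho|=G(g_{-\tau_0}y,y')-G(g_{-\tau_0}y,y)+O(\tau^{1/10}).$$
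The lower left entry of $g_{-\tau_0}\mathsf hg_{\tau_0}$ is $\sigma e^{2\tau_0}=O(\delta)$. So the two values of $G$ change by $O(1)$ under $\mathsf h$, and also under thickening. The second value does not depend on $\gamma'$.

Choose $p\in P$ with
$$p\Delta^+=\{e^t\le\im z\le e^t(1+\vartheta'),\ 0\le\re z/\im z\le1\}.$$
Then $e^{2t}\asymp T$ and $\vartheta'\asymp\vartheta$. Since $w\in W$, we have $\|pg_{\tau_0}\|\le\tau^C$ and $t=\tau+O(\log\tau)$. By \eqref{eq:smooth} and \eqref{eq:thick}, it now suffices to prove the following for a fixed compact $\KK'\subset Y$ and every $j$:
\begin{equation}\label{eq:levels}
\sup_{|I|\le t^{1/9}}\#\{\gamma':\ z_{\gamma'}\in p\Delta^+,\ y_{\gamma'}\in\KK',\ G(\om,y_{\gamma'})\in I\}\le Ct^{-1/10}T\vartheta+E(\om),
\end{equation}
where $\int E\,dm=O(Tt^{-j})$.

Cut $p\Delta^+$ by slope into boxes of type $(T',\vartheta')$ with $T'\asymp e^{(\log t)^2}$. By Lemma~\ref{lem:LLN}, each contains at most $CT'\vartheta$ classes with mark in $\KK'$, apart from an excess whose total over all boxes has mean $O(T(T')^{-c})$. If $s$ is any slope occurring in the box of $\gamma'$, then $G(\om,y_{\gamma'})=G_t(u_{-s}\om)+O(\log T')$. By Proposition~\ref{prop:cocycle}(iii), only a proportion $Ct^{-1/10}+e_t(\om)$ of the boxes can contribute. This proves \eqref{eq:levels}.
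\end{proof}

\section{Compensators and brackets}\label{sec:errors}

We return to the setting of \S\ref{sec:mart}. Given $\KK$ and $M$, a \emph{quadruple} is a tuple $(\gamma,J,\gamma',J')$ in which $\gamma\ne\gamma'$ have good marks, $z_\gamma\in J^*$, $z_{\gamma'}\in J'^*$ and $\im z_\gamma\le\im z_{\gamma'}$.

\begin{lemma}\label{lem:quad}
The expected number of quadruples is bounded independently of $n$. For each $A_0$, the expected number with $|z_\gamma\wedge z_{\gamma'}|\le A_0$ tends to zero, and so does the expected number with $\big|\log(|\rho|r_J/r_{J'})\big|\le A_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:pairSV} and Proposition~\ref{prop:pairs}(i), the first expectation is at most $C(\int\beta)^2$. The second is at most $C\int\beta(z)\int_{p_z^{-1}Q}\beta(z')\,dz'\,dz$, where $Q=W\cap\{|a|\le A_0\}$ is compact. This tends to zero by \eqref{eq:beta}. So for the third we may assume that $|a|$ is arbitrarily large, and then Proposition~\ref{prop:pairs}(iii) applies.
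\end{proof}

\subsection{Proof of Proposition~\ref{prop:comp}} Put $\mathbf I_{\gamma,J}=\eta(\gamma)I_{k_{\gamma,J}}/r_J$. Given $\om$, it has the law of $\mathbf I(1)$. With $z=z_\gamma$ and $y=y_\gamma$, we have
\begin{equation}\label{eq:A}
A_{\gamma,J}=\frac1{|\mathbf I_{\gamma,J}|}\int_{\mathbf I_{\gamma,J}}\one_{B\cap J}(z+r_Jv)\,\one_{Y_1}(\phi_{r_Jv\im z}\,y)\,dv.
\end{equation}
By \eqref{eq:SV} and the invariance of $\nu$, it follows that $\E[A\mid\alpha]=\nu_\alpha(Y_1)|B|$. This is within $C\epsilon$ of $\csv|B|/\alpha$ in $L^1$.

\paragraph*{\bf The diagonal} The sparse intervals contribute at most $6\epsilon\,\one_{Y_1^{\delta_0}}(y)\sum_J\one_{3J}(z)$ to $A_\gamma$, where $3J$ is the concentric interval of triple length. For disjoint intervals on a line, the Hardy--Littlewood maximal inequality gives $\|\sum_J\one_{3J}\|_2^2\le C\sum_J|J|$. So the square of this contribution has integral at most $C\epsilon^2\cdot|B|/\epsilon$.

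The full intervals contribute at most
$$\frac3S\int_{-S}^S\one_B(z+v/\im z)\,\one_{Y_1}(\phi_vy)\,dv.$$
By \eqref{eq:S}, its square has integral at most $9\epsilon|B|$. Hence $\E\sum_\gamma A_\gamma^2\le C\epsilon$.

\paragraph*{\bf Approximation} For $|v|\le S$, approximate $\one_{Y_1}\circ\phi_v$ in $L^1(\nu)$, uniformly in $v$, by functions $\psi_v\in C_c(Y)$ with $0\le\psi_v\le1$. We can do this with finitely many distinct functions, because $\phi$ acts continuously on $L^1(\nu)$. Let $\KK$ contain their supports. Define $\tilde A_{\gamma,J}$ by making this replacement in \eqref{eq:A}.

Averaging over the intervals and summing over $J$ gives
$$\sum_J\E[\tilde A_{\gamma,J}\mid\om]=\bar a(z_\gamma,y_\gamma),\qquad\bar a(z,y)=\sum_if_i(z)\psi_i(y),$$
where the $\psi_i$ are the finitely many approximating functions and $0\le f_i\le\beta$. Put $\bar A(\alpha)=\iint\bar a\,dz\,d\nu_\alpha$, which is bounded uniformly in $n$ and $\alpha$. Let $\tilde A$ be the sum of the $\tilde A_{\gamma,J}$ over classes with good marks.

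Both $\int\beta$ and $\int\beta^2$ are bounded independently of $n$. So by choosing the approximation fine enough, and then $M$ large enough, we obtain for all $n$
$$\E|A-\tilde A|\le\epsilon,\qquad\E\big|\bar A-\E[A\mid\alpha]\big|\le\epsilon,\qquad\E[\tilde A\bar A]\ge\E\bar A^2-\epsilon,\qquad\E\sum_\gamma\Big(\sum_J\tilde A_{\gamma,J}\Big)^2\le C\epsilon.$$

\paragraph*{\bf The off-diagonal terms} Each $\tilde A_{\gamma,J}$ is a uniformly Lipschitz function of the endpoints of $\mathbf I_{\gamma,J}$. For a quadruple, the two intervals are taken at the scales $r_J/|\eta(\gamma)|$ and $r_{J'}/|\eta(\gamma')|$, whose ratio is $|\rho|r_J/r_{J'}$. By \eqref{eq:renewal} and Lemma~\ref{lem:quad}, up to a total error $o(1)$ we may replace each product $\tilde A_{\gamma,J}\tilde A_{\gamma',J'}$ by the product of the conditional means given $\om$. By the same lemma we may assume that $|z_\gamma\wedge z_{\gamma'}|$ is arbitrarily large.

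Now apply \eqref{eq:pairSV} and Proposition~\ref{prop:pairs}(ii) to the pairs $\psi_i,\psi_j$. The terms of $\E\tilde A^2$ with $\gamma\ne\gamma'$ add up to at most $\E\bar A^2+o(1)$. Therefore
$$\E(\tilde A-\bar A)^2=\E\tilde A^2-2\E[\tilde A\bar A]+\E\bar A^2\le C\epsilon+o(1),$$
and the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop:bracket}}

\paragraph*{\bf Square functions} For a pair $(\gamma,J)$ with $x=\re z_\gamma$, put
$$d_k(x)=\operatorname*{avg}_{x+\eta(\gamma)I_k}\one_{B\cap J}-\operatorname*{avg}_{x+\eta(\gamma)I_{k-1}}\one_{B\cap J}.$$
This is the convolution of $\one_{B\cap J}$ with a kernel whose Fourier transform is at most $C\mathsf k(\ell_k\eta(\gamma)\xi)$ in modulus, where $\mathsf k(u)=\min(|u|,1/|u|)$. The lengths decrease geometrically, so $\sum_k\mathsf k(\ell_ku)\le C$. By Plancherel's theorem,
\begin{equation}\label{eq:square}
\int\sum_kd_k(x)^2\,dx\le C|B\cap J|.
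\end{equation}

Choose $\KK$ large and then $M$ large. By \eqref{eq:SV} and \eqref{eq:square}, outside an event whose probability is as small as we wish, uniformly in $n$, every active pair has the following properties:
\begin{itemize}
\item its mark $y$ is good;
\item the function $v\mapsto\one_{Y_1}(\phi_vy)$ is constant on $[-1/M,1/M]$;
\item $\sum_kd_k^2\le M$.
\end{itemize}
Let $e_k$ be the indicator of the condition $1/M<\ell_{k-1}|\eta(\gamma)|\im z_\gamma\le S$. It is non-zero for boundedly many $k$. For $k>k_{\gamma,J}$ with $e_k=0$, we have $\Delta X_{\gamma,J}(k)=\one_{Y_1}(y)\,d_k$. In all cases $|\Delta X_{\gamma,J}(k)|\le1$.

Use primes for the quantities attached to $(\gamma',J')$. For a quadruple with these properties, the bracket is at all times bounded in modulus by
$$\mathcal D=2\sup_k\Big|\sum_{l\le k}d_ld_l'\Big|+\sum_l\big(e_l|d_l'|+|d_l|e_l'+e_le_l'\big).$$
By scale invariance of the intervals, the law of $\mathcal D$ given $\om$ depends only on $z_\gamma,z_{\gamma'},J,J'$ and $\rho$. To compute it we may take $\eta(\gamma)=1$ and $\eta(\gamma')=\rho$.

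\paragraph*{\bf Averaging over the second period} For a function $K\ge0$ of $\rho$, let $\|K\|_*$ be the sum over $j\in\Z$ of its suprema on the sets $j\le\log|\rho|\le j+1$. Fix $z_\gamma$, $J$, $J'$ and $\delta>0$. We claim that
\begin{equation}\label{eq:D}
\int_{J'^*}\E\Big[\mathcal D^2;\ \sum_kd_k^2\le M\Big]\,dx'\le\big(C\delta+K(\rho)\big)|J'^*|,\qquad\|K\|_*\le C_\delta,
\end{equation}
where $x'=\re z_{\gamma'}$ and the expectation is over the intervals.

Fix the intervals. For any sequence $q$ that does not depend on $x'$ or $\rho$, Plancherel's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:planch}
\int\Big|\sum_lq_ld_l'(x')\Big|^2dx'\le C\int\big|\widehat{\one_{B\cap J'}}(\xi)\big|^2\sum_lq_l^2\,\mathsf k(\ell_l\rho\xi)\,d\xi.
\end{equation}
As a function of $\rho$, the right side has $\|\cdot\|_*$ at most $C|J'|\sum_lq_l^2$.

When $\sum_ld_l^2\le M$, we can cut the sequence $(d_l)$ at no more than $M/\delta+1$ indices so that, strictly between consecutive cuts, the sum of squares is at most $\delta$. Every partial sum of $\sum_ld_ld_l'$ is then within $(\delta\sum_ld_l'^2)^{1/2}$ of zero or of a partial sum ending at a cut. By \eqref{eq:square}, this error accounts for the term $C\delta$ in \eqref{eq:D}.

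To the partial sums ending at cuts, apply \eqref{eq:planch} with $q$ a truncation of $(d_l)$. Apply it also to each of the boundedly many terms $e_l|d_l'|$. Finally,
$$\Big(\sum_l(|d_l|+e_l)e_l'\Big)^2\le C\sum_l(d_l^2+e_l)e_l',$$
and each $e_l'$ is the indicator of an interval of bounded length in $\log|\rho|$. Taking the expectation over the intervals proves \eqref{eq:D}.

\paragraph*{\bf Conclusion} By Lemma~\ref{lem:quad} we may restrict to quadruples with $|a|\ge A_0$, for any $A_0$. Fix $z=z_\gamma$ and $J'$. As $z'$ runs over $J'^*$, the point $w=p_zz'$ runs over a horizontal segment of length at most $3S$. Choose a point $w_0\in W$ on it with $|\re w_0|\ge A_0$; if there is none, the segment contributes nothing.

Every point of the segment has the form $\mathsf hw_0$ with $\sigma=0$ and $r=1+O(S/A_0)$. Such a matrix is diagonal, so it preserves $E^+$ and $\rho$. Moreover $\mathsf h^{\pm1}$ sends regular marks to marks that are regular for a slightly larger $\KK$ and $M$. Let $\varpi$ be the distribution of $\rho$ under the restriction of $\Pi_{w_0}$ to marks regular in this wider sense. By \eqref{eq:equiv}, for every $w$ on the segment, the distribution of $\rho$ under the regular part of $\Pi_w$ is at most $2\varpi$.

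By Proposition~\ref{prop:pairs}, the total mass of $\varpi$ is bounded, and $\int K\,d\varpi\le o(1)\|K\|_*$ as $A_0\to\infty$. Now integrate \eqref{eq:D} against $\varpi$, sum over $J$ and $J'$, and integrate over $z$ and the height of $z'$. By \eqref{eq:pairSV}, the expected sum of $\mathcal D^2$ over the quadruples under consideration is at most
$$\big(C\delta+o(1)\,C_\delta\big)\Big(\int\beta\Big)^2.$$
Let $A_0\to\infty$ and then $\delta\to0$. \qed

\section{Cocycle estimates}\label{sec:cocycle}

We prove Proposition~\ref{prop:cocycle}. Let $V=H_0^*$. We replace the norms by uniformly equivalent, rotation invariant Euclidean norms, which changes $G$ by $O(1)$. The transport on $V$ from $\om'$ to $\om$ is adjoint to the transport on $H_0$ from $\om$ to $\om'$, so its norm is $e^{G(\om,\om')}$.

Let $\mathsf T_{t,\theta}$ be the transport on $V$ from $\om$ to $g_tr_\theta\om$. Let $\eta_\theta\in H_0(\om)$ be a unit vector contracted at rate $\lambda$ along this ray. By (K2) and Oseledets' theorem, for almost every $(\om,\theta)$ and uniformly in unit vectors $v\in V$,
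\begin{equation}\label{eq:osel}
\frac{\|\mathsf T_{t,\theta}v\|}{\|\mathsf T_{t,\theta}\|}\to|\eta_\theta(v)|,\qquad\frac1t\log\|\mathsf T_{t,\theta}\|\to\lambda,\qquad\frac1t\log\|\wedge^2\mathsf T_{t,\theta}\|\to\lambda+\lambda',
\end{equation}
where $\lambda'<\lambda$ is the next exponent. We write $\PP_\theta$ for probability with respect to a uniform angle. The next two lemmas adapt arguments of Furstenberg \cite{Fur} and of Chaika and Eskin \cite{CE}.

\begin{lemma}\label{lem:subspace}
For almost every $\om$, every proper subspace $U\subset H_0(\om)$ satisfies $\PP_\theta(\eta_\theta\in U)=0$.
\end{lemma}

\begin{proof}
The line $\R\eta_\theta$ depends only on the endpoint of the ray at infinity. So its law $\varkappa_\om$ satisfies $\varkappa_\om=\frac1{2\pi}\int\varkappa_{g_sr_\theta\om}\,d\theta$, and its measure class is constant along orbits. The least dimension $d$ of a subspace of positive measure is therefore constant almost everywhere.

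Distinct subspaces of dimension $d$ meet in null sets. So their largest measure $f(\om)$ is attained by finitely many of them. We have $f\le\mathcal A_sf$, and equality holds because both sides have the same integral. Hence the finite set of maximizers is equivariant.

The group in (K3) is connected, so it preserves each maximizer. Its proper invariant subspaces lie in $\mathrm{Rel}$. But $\eta_\theta\notin\mathrm{Rel}$, since its exponent is non-zero. So the maximizer is $H_0$.
\end{proof}

For almost every $\om$, no non-zero integer class annihilates $H_0(\om)$. Indeed, such a class would be dual to a real combination of $\re\om$ and $\im\om$, which in genus at least two happens only on a null set. Since $E^+(\om)=\R\eta_{\pi/2}$, part (i) of the proposition follows from Lemma~\ref{lem:subspace} and rotation invariance.

\begin{lemma}\label{lem:LD}
For all $t,D\ge0$,
$$\int\sup_{\|v\|=1}\PP_\theta\big(\|\mathsf T_{t,\theta}v\|<e^{-D}\|\mathsf T_{t,\theta}\|\big)\,d\mu\le Ce^{-cD}.$$
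\end{lemma}

\begin{proof}
Fix a small $\epsilon_1>0$ and then a much smaller $\epsilon_2>0$. By \eqref{eq:osel}, Lemma~\ref{lem:subspace} and compactness of the unit sphere, for large $L$ there is a rotation invariant set $\mathcal G$ with $\mu(\mathcal G)\ge1-\epsilon_2$ and the following property. For $\om\in\mathcal G$ and every $v$, with probability at least $1-\epsilon_2$,
\begin{equation}\label{eq:step}
\|\mathsf T_{L,\theta}v\|\ge e^{(\lambda-\epsilon_1)L}\|v\|\qquad\text{and}\qquad\|\wedge^2\mathsf T_{L,\theta}\|\le e^{(\lambda+\lambda'+\epsilon_1)L}.
\end{equation}
By (K1) we may also assume that $\mathcal A_L$ has norm at most $\epsilon_2$ on functions of mean zero.

Consider the walk $\om_j=g_Lr_{\theta_j}\om_{j-1}$, where $\om_0$ has law $\mu$ and the angles are independent and uniform. Let $\mathsf T_j$ be the transport from $\om_0$ to $\om_j$, and let $v$ be a unit vector depending measurably on $\om_0$. A step \emph{fails} if \eqref{eq:step} fails for the current vector.

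Any $k$ given steps all start in $\mathcal G$ and fail with probability at most $\epsilon_2^k$. They all start outside $\mathcal G$ with probability at most $(2\epsilon_2)^k$, since $\one_{\mathcal G^c}\mathcal A_L^i\one_{\mathcal G^c}$ has norm at most $2\epsilon_2$ for $i\ge1$. By a union bound, more than $\epsilon_1j$ of the first $j$ steps fail with probability at most $Ce^{-j}$. A single step changes norms by a factor of at most $e^{CL}$. So, outside an event of probability $Ce^{-j_0}$,
$$\|\wedge^2\mathsf T_j\|\le e^{-cj}\|\mathsf T_jv\|^2\qquad\text{for all }j\ge j_0.$$

For a unit vector $v'$, write $\mathsf T_jv'=a_j\mathsf T_jv+v_j$ with $v_j\perp\mathsf T_jv$. Then $\|v_j\|\le e^{-cj}\|\mathsf T_jv\|$, so $|a_{j+1}-a_j|\le Ce^{-cj}$ for $j\ge j_0$. Since $|a_{j_0}|\le e^{Cj_0}$, we obtain $\|\mathsf T_j\|\le e^{Cj_0}\|\mathsf T_jv\|$ for all $j$.

The product of the matrices $g_Lr_{\theta_j}$ is almost surely unbounded \cite{Fur}. Stop when its norm first reaches $e^t$. This time does not depend on $\theta_1$. So the product then has the form $r_{\theta'}g_{t'}r_\theta$, where $t\le t'\le t+L$ and $\theta$ is uniform and independent of $\om_0$. Taking $j_0$ to be a small multiple of $D$ proves the lemma.
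\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cocycle}(ii)]
Letting $t\to\infty$ in Lemma~\ref{lem:LD} and using \eqref{eq:osel} gives
$$\int\sup_{\|v\|=1}\PP_\theta\big(|\eta_\theta(v)|<e^{-D}\big)\,d\mu\le Ce^{-cD}.$$
For each $\theta'$ there is a unit vector $v\in V(\om)$ with $\|\xi\|_{g_tr_{\theta'}\om}\ge ce^{G_t(r_{\theta'}\om)}|\xi(v)|$ for all $\xi\in H_0(\om)$. So for independent $\theta$ and $\theta'$, outside an event of probability $Ce^{-cD}$, the vector $\eta_\theta$ is stretched along the ray $\theta'$ by at least $e^{G_t(r_{\theta'}\om)-D}$.

Now choose $g$ from Haar measure on a small neighborhood of the identity. Then $g\om$ has law $\mu$. The backward and forward endpoints $(\theta,\theta')$ of its geodesic have a bounded joint density, and $E^+(g\om)=\R\eta_\theta$. The geodesic stays at bounded distance from the ray $\theta'$, so (ii) follows.
\end{proof}

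\begin{proof}[Proof of Proposition~\ref{prop:cocycle}(iii)]
Put $D=\lceil\log^2t\rceil$ and
$$\varphi(\om,\xi)=\frac1{2\pi}\int e^{i\xi G_t(r_\theta\om)}\,d\theta.$$
Fix $\xi$ with $t^{-1/4}\le|\xi|\le t^{-1/8}$ and put $L=\xi^{-2}$. By (K4), $\left|\int e^{i\xi G_L}\,d\mu\right|\le1-c$ for large $t$.

Consider a walk $\om_j=g_{t_j}r_{\theta_j}\om_{j-1}$ with step lengths $D,L,D,L,\dots,L,D,t_*$. There are $D$ steps of length $L$, and $t_*$ is chosen so that the total length is $t$. Call the steps of length $L$ and $t_*$ \emph{long}. Outside an event of probability $O(De^{-cD})$, two things hold.

First, each step increases the logarithm of the norm of the matrix product by at least $t_j-D$. So the whole product is $r_{\theta'}g_{t'}r_\theta$ with $t'=t+O(D^2)$. Here $\theta$ is uniform and independent of $\om_0$.

Second, the transport is almost multiplicative. Modulo rotations, the reversed walk is a stationary walk of the same kind. Carry a vector of $V$ backwards along it and apply Lemma~\ref{lem:LD} at each long step. This shows that $G$, taken between the two ends of the walk, is within $O(D^2)$ of the sum of its values on the long steps.

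Together these give
$$G_t(r_\theta\om_0)=\sum_{j\text{ long}}G_{t_j}(r_{\theta_j}\om_{j-1})+O(D^2).$$
Define $\mathcal L_sf(\om)=\frac1{2\pi}\int e^{i\xi G_s(r_\theta\om)}f(g_sr_\theta\om)\,d\theta$, a contraction on rotation invariant functions in $L^2(\mu)$. Then
$$\varphi(\cdot,\xi)=\mathcal A_D(\mathcal L_L\mathcal A_D)^D\mathcal L_{t_*}1+O(|\xi|D^2),$$
up to an error of $L^1$ norm $O(De^{-cD})$. By (K1), $\mathcal A_D$ is within $O(e^{-cD})$ of the projection onto constants. So the first term has $L^2$ norm at most $(1-c)^D+O(De^{-cD})$. Both bounds decay faster than any power of $t$.

Esseen's concentration inequality now gives
$$\sup_{|I|\le Ct^{1/8}}\PP_\theta\big(G_t(r_\theta\om)\in I\big)\le Ct^{1/8}\int_{|\xi|\le t^{-1/8}}|\varphi(\om,\xi)|\,d\xi\le Ct^{-1/8}D^2+e_t(\om),$$
with $\int e_t\,d\mu=O(t^{-j})$ for every $j$. Finally, for $\tan\theta=s\in[0,1]$ the surfaces $g_tu_{-s}\om$ and $g_tr_\theta\om$ differ by a bounded element of $SL(2,\R)$. This proves (iii).
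\end{proof}

\end{document}
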